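\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\Dec}{\mathrm{Dec}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Decoupling for sets in convex position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any $N$ separated Macbeath regions of any bounded convex set in $\R^n$ can be $\ell^2(L^p)$ decoupled at cost $N^\eps$ for $2\le p\le \frac{2n}{n-1}$. There is no assumption on smoothness, curvature or the number of scales. In particular, exponential sums over the $N$ vertices of an arbitrary polytope have square root cancellation in this range, and their $L^1$ norm is $N^{1/2-o(1)}$.
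\end{abstract}

\maketitle

\section{Introduction}

An exponential sum whose frequencies lie on a curved hypersurface in $\R^n$ has an $L^p$ norm close to its $L^2$ norm for a range of exponents $p>2$. For the circle this goes back to Zygmund \cite{Zy}. For $\delta$-separated points on a positively curved hypersurface it was proved, with a loss of $\delta^{-\eps}$, by Bourgain \cite{Bo} for $p\le \frac{2n}{n-1}$ and by Bourgain and Demeter \cite{BD} for $p\le\frac{2(n+1)}{n-1}$.

These estimates say nothing when $\delta^{-1}$ is very large in terms of the number $N$ of frequencies, and Bourgain and Demeter \cite[Section 2]{BD} asked for versions in which the loss depends only on $N$. Such \emph{diameter-free} estimates have recently been found for convex curves \cite{CDW}, for algebraic surfaces in $\R^3$ \cite{JW}, and in the presence of positive curvature \cite{Du,Lossless}.

In the plane, convexity is the only hypothesis needed. This raises the question of whether, in every dimension, convexity alone forces square root cancellation in $L^p$ for some $p>2$. In this paper we show that it does, up to $N^\eps$, in the whole of Bourgain's range $p\le\frac{2n}{n-1}$. See Theorems \ref{thm:main} and \ref{thm:points} below.

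\subsection{Decoupling inequalities for convex sets in $\R^n$}

A general convex set has no preferred scale, so we describe its frequency boxes with an affine invariant metric due to Thompson \cite{Th}.

\begin{defn}
Let $\Omega\sub\R^n$ be nonempty, bounded, open and convex, and let $\A(\Omega)$ be the set of affine functions that are positive on $\Omega$. For $\xi,\xi'\in\Omega$ put
\[
d_\Omega(\xi,\xi'):=\sup_{\ell\in\A(\Omega)}\Big|\log\frac{\ell(\xi)}{\ell(\xi')}\Big|,\qquad
B_\Omega(\xi,r):=\{\xi':d_\Omega(\xi,\xi')\le r\}.
\]
A set $X$ is $r$-separated in $\Omega$ if $d_\Omega(\xi,\xi')\ge r$ for all distinct $\xi,\xi'\in X$.
\end{defn}

Up to dilation about $\xi$ by absolute constants, $B_\Omega(\xi,1)$ is the Macbeath region $\Omega\cap(2\xi-\Omega)$ of \cite{Ma}. If $\Omega$ is an interval, these regions are the Littlewood--Paley intervals. If $\Omega$ is the unit ball, they are the usual $\delta^{1/2}\times\dots\times\delta^{1/2}\times\delta$ plates, where $\delta$ is the distance from $\xi$ to the sphere.

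\begin{defn}
We denote by $\Dec_n(N,p)$ the least constant such that
\begin{equation}\label{eq:dec}
\Big\|\sum_{\xi\in X}f_\xi\Big\|_{p}\le \Dec_n(N,p)\Big(\sum_{\xi\in X}\|f_\xi\|_{p}^2\Big)^{1/2}
\end{equation}
for every $\Omega\sub\R^n$ as above, every set $X$ of at most $N$ points that is $10$-separated in $\Omega$, and all $f_\xi\in L^p(\R^n)$ Fourier supported in $B_\Omega(\xi,1)$.
\end{defn}

The numbers $1$ and $10$ play no special role (Lemma \ref{lem:parameters}). Trivially, $1\le\Dec_n(N,p)\le N^{1/2}$.

\subsection{Main decoupling results}

\begin{thm}[Decoupling for arbitrary convex sets]\label{thm:main}
Let $n\ge2$ and $2\le p\le\frac{2n}{n-1}$. Then for every $\eps>0$,
\[
\Dec_n(N,p)\lesssim_{n,p,\eps}N^\eps .
\]
\end{thm}

The $N$ regions may have unrelated shapes, sizes and distances from the boundary. This allows us to shrink them to points. A finite set is in \emph{convex position} if each of its points is a vertex of its convex hull. For a finite exponential sum $F$ we write
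\[
\|F\|_{L^p_\#}:=\lim_{R\to\infty}\Big(\frac1{R^n}\int_{[0,R]^n}|F|^p\Big)^{1/p},
\]
which is the norm of $L^p(\T^n)$ when the frequencies are integral.

\begin{thm}[Discrete restriction for sets in convex position]\label{thm:points}
Let $n\ge 2$ and let $X\sub\R^n$ be a set of $N$ points in convex position. Then for $2\le p\le\frac{2n}{n-1}$, $\eps>0$ and all complex numbers $a_\xi$,
\[
\Big\|\sum_{\xi\in X}a_\xi e^{2\pi i\xi\cdot x}\Big\|_{L^p_\#}\lesssim_{n,\eps}N^\eps\Big(\sum_{\xi\in X}|a_\xi|^2\Big)^{1/2}.
\]
\end{thm}

For example, $X$ may be any finite subset of the graph of any strictly convex function. We record three consequences. The first determines the exponent in Littlewood's $L^1$ problem for sets in convex position.

\begin{cor}\label{cor:applications}
Let $X$ be as in Theorem \ref{thm:points}, and let $\eps>0$.
\begin{enumerate}
\item We have $N^{1/2-\eps}\lesssim_{n,\eps}\big\|\sum_{\xi\in X}e^{2\pi i\xi\cdot x}\big\|_{L^1_\#}\le N^{1/2}$.
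\item For $k\ge2$, the equation $\xi_1+\dots+\xi_k=\xi_{k+1}+\dots+\xi_{2k}$ has $O_{n,\eps}(N^{2k-\frac n{n-1}+\eps})$ solutions in $X$.
\item For every finite $Y\sub\R^n$ we have $\#(X+Y)\gtrsim_{n,\eps}N^{1-\eps}(\#Y)^{1/n}$.
\end{enumerate}
\end{cor}

\subsection{Diameter-free decoupling up to the critical exponent}

We do not expect our range of $p$ to be the largest possible. Lattice points on a paraboloid show only that $p\le\frac{2(n+1)}{n-1}$ is necessary.

\begin{conj}\label{conj}
Theorems \ref{thm:main} and \ref{thm:points} hold for $2\le p\le\frac{2(n+1)}{n-1}$.
\end{conj}

We do not prove Conjecture \ref{conj} for any $p>\frac{2n}{n-1}$. Larger exponents are known under further hypotheses. For $n=2$, Cushman, Demeter and Wu \cite{CDW} proved the bound $N^{3+\eps}$ for the three-fold additive energy of points on a strictly convex curve, which corresponds to $p=6$. Earlier, Roy \cite{Roy} had proved decoupling for all convex curves with a loss depending on the scale. Jing and Wu \cite{JW} proved the energy bound corresponding to $p=4$ for algebraic surfaces in $\R^3$, with a constant depending on the degree. Below the critical exponent, decoupling with no loss is due to Du \cite{Du} for the parabola and to \cite{Lossless} for positively curved hypersurfaces.

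When $n\ge3$, these results do not give bounds that are uniform over sets in convex position, since such a set need not lie on a hypersurface of bounded degree or of controlled curvature. As far as we know, Theorem \ref{thm:points} has not appeared in the literature for any $p>2$ in any dimension $n\geq 3$.

\subsection{Main ideas}

We work with a class of configurations that is closed under affine maps, split off a degenerate part, and treat it by decoupling in one dimension lower. This is the scheme of the degeneracy locating principle of Li and Yang \cite{LY24}, \cite[Section 3]{LY25}. The rest is treated by a version of the broad--narrow argument of Bourgain and Guth \cite{BG}. Each step has to be made independent of the number of scales.

\subsubsection{Locating the degenerate part}
A large subset of $X$ is degenerate if the projection of $\Omega$ along some direction already divides it into small groups. After removing such subsets, we use a weak $\eps$-net to build a polytope with few facets containing $\Omega$. Its Macbeath regions divide the remaining points into cells. For every hyperplane through the origin, the cells whose normals do not lie strictly on one side of it contain only a small fraction of the points.

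\subsubsection{The narrow case}
It follows that a family of cells with no transversal $n$-tuple contains few points. We therefore do not project such a family. We apply to it the inequality we are trying to prove, and we gain because the family is small. The family that matters depends on the point $x$ of physical space, and there is no common scale at which the functions attached to the cells are locally constant. We enlarge the family repeatedly until it stabilises on all the relevant dual boxes.

\subsubsection{The transversal case}
Transversal cells lie above Lipschitz graphs with small slope. The multilinear Kakeya inequality for Lipschitz tubes \cite{Gu} loses a small power of the ratio of the scales, which we cannot afford. Below the endpoint we prove a substitute with no such loss.

\subsection{Outline of the paper}
Sections \ref{sec:prelim} and \ref{sec:tools} collect the geometric preliminaries and the tools we quote. Section \ref{sec:LW} proves the Loomis--Whitney type inequality, which is applied to transversal cells in Section \ref{sec:transversal}. Section \ref{sec:narrow} contains the broad--narrow inequality, and Section \ref{sec:partition} constructs the cells. We prove Theorem \ref{thm:main} in Section \ref{sec:induction}, and Theorem \ref{thm:points} and Corollary \ref{cor:applications} in Section \ref{sec:sums}.

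\subsection{Notation}
\begin{enumerate}
\item We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$. The constant may depend on the dimension, on the Lebesgue exponents, and on any parameters shown as subscripts.
\item The letter $\Omega$ always denotes a nonempty bounded open convex set.
\item Given functions $(f_\xi)_{\xi\in X}$ and $\tau\sub X$, we put $f_\tau:=\sum_{\xi\in\tau}f_\xi$ and $S(\tau):=(\sum_{\xi\in\tau}\|f_\xi\|_p^2)^{1/2}$.
\item The standard basis of $\R^n$ is $\mathbf e_1,\dots,\mathbf e_n$, and $\Gamma_a(\rho):=\{\omega\in\R^n:|\omega_a|\le\rho|\omega|\}$.
\item $M$ is the uncentred maximal operator over axis-parallel cubes. Functions on $\T^n=\R^n/\Z^n$ are identified with periodic functions.
\end{enumerate}

\section{Preliminaries of convex sets}\label{sec:prelim}

For $\xi\in\Omega$ define the norm
\[
|v|_\xi:=\sup_{\ell\in\A(\Omega)}\frac{|\nabla\ell\cdot v|}{\ell(\xi)},\qquad v\in\R^n .
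\]
By John's theorem, it is comparable to the Euclidean norm after a linear change of coordinates. The balls $B_\Omega(\xi,r)$ are compact and convex, and $d_{\Omega_0}\le d_\Omega$ on $\Omega$ whenever $\Omega\sub\Omega_0$.

\begin{lem}\label{lem:geometry}
Let $\xi\in\Omega$.
\begin{enumerate}
\item If $d_\Omega(\xi,\xi')\le R$, then $|\xi'-\xi|_\xi\le e^R-1$ and $|v|_{\xi'}\le e^R|v|_\xi$ for all $v$.
\item If $|v|_\xi\le t<1$, then $\xi+v\in\Omega$ and $d_\Omega(\xi,\xi+v)\le-\log(1-t)$.
\item An $r$-separated set has $O_{r,R}(1)$ points in $B_\Omega(\xi,R)$.
\item There are $\ell_1,\dots,\ell_n\in\A(\Omega)$ with $|v|_\xi\le2n\max_j|\nabla\ell_j\cdot v|/\ell_j(\xi)$ for all $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) follow from the definitions, since $\Omega$ is the intersection of the sets $\{\ell>0\}$, $\ell\in\A(\Omega)$. By these two parts, the points in (3) lie in a ball of radius $e^R$ for the norm $|\cdot|_\xi$ and are $e^{-R}(1-e^{-r})$-separated in that norm. Comparing volumes gives (3). For (4), choose the $\ell_j$ so that $|\det(\nabla\ell_j/\ell_j(\xi))_j|$ is at least half of its supremum. By Cramer's rule, every vector $\nabla\ell/\ell(\xi)$ is a combination of these $n$ vectors with coefficients in $[-2,2]$.
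\end{proof}

\section{Main tools}\label{sec:tools}

\subsection{Classical results}
The first two results can be found in \cite[Chapters II and IV]{St}.

\begin{thm}[Littlewood--Paley]\label{thm:LP}
Let $C\ge1$.
\begin{enumerate}
\item Let $2\le p<\infty$ and let $\ell$ be a nonconstant affine function. If $g_k$ is Fourier supported in $\{2^k/C\le\ell\le C2^k\}$, then $\|\sum g_k\|_p\lesssim_C(\sum\|g_k\|_p^2)^{1/2}$.
\item Let $1<s<\infty$. If $g_k$ is Fourier supported in $\{2^k/C\le|\omega|\le C2^k\}$, then $\|\sum g_k\|_s\lesssim_C\|(\sum|g_k|^2)^{1/2}\|_s$.
\end{enumerate}
\end{thm}

\begin{thm}[Mikhlin--H\"ormander]\label{thm:Mikhlin}
Let $\mu$ be a smooth function on $\R^n\setminus\{0\}$ with values in a Hilbert space $\mathcal H$, such that $\|\partial^\alpha \mu(\omega)\|_{\mathcal H}\le A|\omega|^{-|\alpha|}$ for $|\alpha|\le n+1$. Then $\mu(D)$ maps $L^1$ to $L^{1,\infty}(\mathcal H)$, and $L^s$ to $L^s(\mathcal H)$ for $1<s<\infty$, with norm $O(A)$.
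\end{thm}

The weak type bound also holds on $\T^n$ for trigonometric polynomials $F$ of mean zero. To see this, apply it to $F(x)\psi(x/R)$, where $\psi$ is Schwartz and $\widehat\psi$ has compact support, and let $R\to\infty$.

\begin{thm}[Weak $\eps$-nets \cite{ABFK}]\label{thm:net}
For every finite $X\sub\R^n$ and $0<\eps<1$ there is a set of $O(\eps^{-n-1})$ points that meets every convex set containing more than $\eps\#X$ points of $X$.
\end{thm}

\subsection{Elementary properties of the decoupling constant}
In this subsection, $2\le p<\infty$, $X$ is a finite $r$-separated set in $\Omega\sub\R^n$, and $f_\xi$ is Fourier supported in $B_\Omega(\xi,R)$. Constants may depend on $r$ and $R$.

\begin{lem}\label{lem:parameters}
We have $\|f_X\|_p\lesssim\Dec_n(\#X,p)S(X)$.
\end{lem}

\begin{proof}
Fix $\xi$ and take a smooth partition of unity at a small scale $c(R)$, in coordinates in which $|\cdot|_\xi$ is comparable to the Euclidean norm. By Lemma \ref{lem:geometry} (1) and (2), this writes $f_\xi$ as a sum of $O(1)$ functions $f_{\xi,k}$ of norm $O(\|f_\xi\|_p)$, each Fourier supported in a ball $B_\Omega(\zeta_{\xi,k},1)$ with $\zeta_{\xi,k}\in B_\Omega(\xi,R)$. By Lemma \ref{lem:geometry} (3) and greedy colouring, $X$ is a union of $O(1)$ sets that are $(10+2R)$-separated. Apply \eqref{eq:dec} for each of these sets and each $k$.
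\end{proof}

\begin{lem}\label{lem:weights}
Suppose that $\Dec_n(N,p)\le AN^\alpha$ for all $N$, and let $\alpha'>\alpha\geq 0$. If $w_\xi>0$ and $\sum_{\xi\in X} w_\xi\le1$, then
\[
\|f_X\|_p\lesssim_{A,\alpha,\alpha'}\Big(\sum_{\xi\in X} w_\xi^{-2\alpha'}\|f_\xi\|_p^2\Big)^{1/2}.
\]
The same is true for functions on $\R^{n+1}$ that are Fourier supported in $B_\Omega(\xi,R)\times\R$.
\end{lem}

\begin{proof}
For $k\ge0$, at most $2^{k+1}$ points have $2^{-k-1}<w_\xi\le2^{-k}$. Apply Lemma \ref{lem:parameters} to each such class and sum the series $\sum_k2^{-k(\alpha'-\alpha)}$. For the last statement, freeze the last variable and then use Minkowski's inequality.
\end{proof}

\begin{lem}\label{lem:polytope}
If $\Omega=\{\ell_1>0,\dots,\ell_m>0\}$ is a polytope, then $\|f_X\|_p\lesssim m^{n/2}S(X)$. In particular, $\Dec_1(N,p)\lesssim1$.
\end{lem}

\begin{proof}
By Farkas' lemma, every $\ell\in\A(\Omega)$ is a nonnegative combination of $1,\ell_1,\dots,\ell_m$. Hence $|v|_\xi=\max_j|\nabla\ell_j\cdot v|/\ell_j(\xi)$. Assign to $\xi\in X$ an $n$-element set $I$ of indices that maximises $|\det(\nabla\ell_j/\ell_j(\xi))_{j\in I}|$. Then $|v|_\xi\le n\max_{j\in I}|\nabla\ell_j\cdot v|/\ell_j(\xi)$. At the cost of $m^{n/2}$, we may assume that $I$ is the same for all $\xi$.

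Group the points according to the vector $(\lfloor\log_2\ell_j(\xi)\rfloor)_{j\in I}$. By $n$ applications of Theorem \ref{thm:LP} (1), the groups decouple at cost $O(1)$. If $\xi,\xi'$ are in the same group, then $|\xi-\xi'|_\xi\le n$ and $|\xi-\xi'|_{\xi'}\le n$, so $d_\Omega(\xi,\xi')\le\log(1+n)$. Each group therefore has $O(1)$ points.
\end{proof}

\section{A Loomis--Whitney inequality across all scales}\label{sec:LW}

A function Fourier supported in $\Gamma_a(0)$ does not depend on $x_a$. The next result says that part of the Loomis--Whitney inequality survives when $\Gamma_a(0)$ is replaced by a narrow cone.

\begin{prop}\label{prop:LW}
Let $n\ge2$ and $1<s<\frac n{n-1}$. There is $\rho=\rho(n,s)\in(0,1)$ with the following property. For $1\le a\le n$, let $h_a=g_a+b_a\ge0$, where $g_a,b_a\in L^s(\R^n)$ and $g_a$ is Fourier supported in $\Gamma_a(\rho)$. Then
\[
\Big\|\prod_{a=1}^nh_a^{1/n}\Big\|_s\lesssim\big(\max_a\|h_a\|_s\big)^{1-\frac1n}\big(\max_a\|b_a\|_s\big)^{\frac1n}.
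\]
\end{prop}

We use a stopped form of the heat flow argument of Bennett, Carbery and Tao \cite{BCT}, and iterate it by the good-$\lambda$ method of Burkholder and Gundy \cite{BuG}. The idea of controlling a martingale square function in one direction by a singular integral appears in work of M\"uller \cite{Mu}. Throughout this section we fix $\kappa$ with $\frac sn<\kappa<\frac1{n-1}$, and note that $n\kappa<2$.

\subsection{A bounded range of heights}

\begin{lem}\label{lem:torus}
Let $\Lambda\ge2$ and $\sigma=\Lambda^{-3}$. For $1\le a\le n$, let $H_a=G_a+B_a\ge0$ on $\T^n$, where $\|H_a\|_1\le1$, $\|B_a\|_1\le\sigma$ and $\widehat G_a$ is supported in $\Gamma_a(\sigma)$. Then for all $\lambda_1,\dots,\lambda_n\in[1,\Lambda]$,
\[
\big|\{x\in\T^n:1+MH_a(x)\ge\lambda_a\text{ for all }a\}\big|\lesssim\prod_a\lambda_a^{-\kappa},
\]
with a constant independent of $\Lambda$.
\end{lem}

\begin{proof}
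By convolving with Fej\'er kernels and using Fatou's lemma, we may assume that all the functions are trigonometric polynomials.

\emph{Step 1: the square function in the direction $\mathbf e_a$.} Let $P_t=e^{t\Delta/2}$ and
\[
\mathcal S_aF(x):=\Big(\int_0^\infty P_t\big(|\partial_aP_tF|^2\big)(x)\,dt\Big)^{1/2}.
\]
Let $\gamma$ be the standard Gaussian measure on $\R^n$ and $\mathcal H=L^2(d\gamma(y)\,dt)$. Then $\mathcal S_aF=\|\mu_a(D)F\|_{\mathcal H}$, where
\[
\mu_a(\omega)(y,t)=2\pi i\omega_a\exp\big(-2\pi^2t|\omega|^2+2\pi i\sqrt t\,y\cdot\omega\big).
\]
This multiplier satisfies the hypothesis of Theorem \ref{thm:Mikhlin} with $A\lesssim1$. Let $\omega'$ be $\omega$ with its $a$-th coordinate deleted, and let $\chi$ be a smooth function equal to $1$ on $[-2,2]$ and supported in $[-4,4]$. On the nonzero frequencies of $G_a$, the multiplier $\mu_a$ agrees with $\mu_a(\omega)\chi(\omega_a/(\sigma|\omega'|))$. After the substitution $\omega_a=\sigma\tilde\omega_a$, the latter is supported in $\{|\tilde\omega_a|\le4|\omega'|\}$ and satisfies the hypothesis of Theorem \ref{thm:Mikhlin} with $A\lesssim\sigma$, because of the factor $\omega_a$. Weak type norms of multipliers on $\R^n$ are unchanged by linear substitutions, and $\mathcal S_a$ annihilates constants. Since $\|G_a\|_1\le2$ and $\|B_a\|_1\le\sigma$, we get
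\begin{equation}\label{eq:weak}
|\{x\in\T^n:\mathcal S_aH_a(x)>t\}|\lesssim\sigma/t,\qquad t>0.
\end{equation}

\emph{Step 2: the stopped heat flow.} Let $(W_t)_{0\le t\le1}$ be Brownian motion on $\T^n$ with $W_0$ uniformly distributed. The martingales $U_a(t)=P_{1-t}H_a(W_t)$ are nonnegative and continuous, and $U_a(0)\lesssim1$. Let $T_a$ be the first time at which
\[
U_a(t)\ge c_0\lambda_a\quad\text{or}\quad V_a(t):=\int_0^t|\partial_aP_{1-t'}H_a(W_{t'})|^2dt'\ge\Lambda^{-2},
\]
with $T_a=1$ if there is no such time. The constant $c_0=c_0(n)\le1$ is chosen in Step 3. Put $Y_a(t)=1+U_a(\min(t,T_a))$ and $Z=\prod_aY_a^\kappa$. Then $1\le Y_a\lesssim\Lambda$, so $Z\lesssim\Lambda^2$. Writing $v_{ab}=1_{t<T_a}Y_a^{-1}\partial_bP_{1-t}H_a(W_t)$, It\^o's formula shows that the drift of $Z$ is
\[
\frac Z2\sum_b\Big[\kappa^2\Big(\sum_av_{ab}\Big)^2-\kappa\sum_av_{ab}^2\Big].
\]
Since $\kappa(n-1)<1$, we have $\kappa(\sum_av_{ab})^2\le\sum_{a\ne b}v_{ab}^2+Cv_{bb}^2$. The drift is thus at most $C\Lambda^2\sum_bv_{bb}^2$. As $\int_0^1v_{bb}^2\,dt\le\Lambda^{-2}$, we conclude that
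\begin{equation}\label{eq:EZ}
\mathbb E\,Z(1)\lesssim1.
\end{equation}

\emph{Step 3: conditioning on the endpoint.} Suppose that $1+MH_a(x)\ge\lambda_a$ and $\mathcal S_aH_a(x)^2\le\Lambda^{-2}/(4n)$ for all $a$, and condition on $W_1=x$. Then $W_{1-t}$ is Brownian motion started at $x$. The conditional mean of $V_a(1)$ is at most $\mathcal S_aH_a(x)^2$, so with probability at least $3/4$ we have $V_a(1)<\Lambda^{-2}$ for all $a$.

If $\lambda_a\le2^{n+2}$, then trivially $Y_a(1)\gtrsim\lambda_a$. Otherwise $x$ lies in a cube on which $H_a$ has average at least $\lambda_a/2$, and its side $r_a$ is less than $1$ because $\|H_a\|_1\le1$. For a suitable $C_n$, with probability at least $3/4$ the point $W_{1-r_a^2}$ is within $C_nr_a$ of $x$ for all such $a$. In that event $U_a(1-r_a^2)\ge c_0\lambda_a$, if $c_0$ is small enough.

Hence $Z(1)\gtrsim\prod_a\lambda_a^\kappa$ with conditional probability at least $1/2$. By \eqref{eq:EZ}, the points $x$ considered form a set of measure $O(\prod_a\lambda_a^{-\kappa})$. By \eqref{eq:weak}, the points excluded by the condition on $\mathcal S_aH_a$ have measure $O(\sigma\Lambda)$, and $\sigma\Lambda=\Lambda^{-2}\le\prod_a\lambda_a^{-\kappa}$.
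\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Proposition \ref{prop:LW}]
Let $\Theta$ be a large constant, $\Lambda=2\Theta^2$, $\sigma=\Lambda^{-3}$ and $\rho=\sigma/2$. For a dyadic cube $Q$, let $m_Q(f)$ be the supremum of the averages of $|f|$ over the cubes containing $Q$. When $Q$ is replaced by a child, $m_Q(f)$ is multiplied by a factor between $1$ and $2^n$. Put
\[
\Phi_Q=\prod_am_Q(h_a)^{1/n},\quad\Phi(x)=\sup_{Q\ni x}\Phi_Q,\quad\Psi=\max_a\Big(Mb_a\prod_{a'\ne a}Mh_{a'}\Big)^{1/n}.
\]
Then $\prod_ah_a^{1/n}\le\Phi\le\prod_a(Mh_a)^{1/n}$ almost everywhere, so $\Phi\in L^s$. By H\"older's inequality and the maximal theorem, it suffices to prove $\|\Phi\|_s\lesssim_\Theta\|\Psi\|_s$. This follows by integrating against $\lambda^{s-1}d\lambda$ the inequality
\begin{equation}\label{eq:goodlambda}
|\{\Phi>\Theta\lambda\}|\le\tfrac12\Theta^{-s}|\{\Phi>\lambda\}|+|\{\Psi>\sigma^{1/n}\lambda\}|,\qquad\lambda>0.
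\end{equation}

The set $\{\Phi>\lambda\}$ is the disjoint union of the maximal dyadic cubes $Q$ with $\Phi_Q>\lambda$, and these satisfy $\Phi_Q\le2^n\lambda$. If $m_Q(b_a)>\sigma m_Q(h_a)$ for some $a$, then $\Psi>\sigma^{1/n}\lambda$ on $Q$. So fix a maximal $Q$ with $m_Q(b_a)\le\sigma m_Q(h_a)$ for all $a$. By scaling we may assume that $Q$ has side $1$.

Take a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $3Q$ and $\widehat\psi$ supported in $\{|\omega|\le1/4\}$. We can arrange that $\int\psi|f|\le C_1m_Q(f)$ for all $f$, with $C_1=C_1(n)$. Let $H_a,G_a,B_a$ be the $\Z^n$-periodisations of $\psi h_a,\psi g_a,\psi b_a$, each divided by $C_1m_Q(h_a)$. Then $\|H_a\|_1\le1$ and $\|B_a\|_1\le\sigma$. If $\widehat G_a(k)\ne0$, then $|k_a|\le\rho|k|+1/2$, and since $k_a$ is an integer this gives $|k_a|\le\sigma|k|$. Thus Lemma \ref{lem:torus} applies.

Let $x\in Q$ and let $Q'\ni x$ be dyadic. A cube containing $Q'$ either lies in $3Q$, or is contained together with $Q$ in a cube of twice its side. Therefore $m_{Q'}(h_a)\lesssim m_Q(h_a)(1+MH_a(x))$, and $\Phi(x)>\Theta\lambda$ implies
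\[
\prod_a(1+MH_a(x))\gtrsim\Theta^n.
\]
The set where some $MH_a$ exceeds $\Theta^2$ has measure $O(\Theta^{-2})$. We split the rest according to the dyadic sizes of the $n$ functions $1+MH_a$ and apply Lemma \ref{lem:torus}. This gives
\[
|\{x\in Q:\Phi(x)>\Theta\lambda\}|\lesssim(\log\Theta)^n\Theta^{-n\kappa}|Q|.
\]
Since $n\kappa>s$, inequality \eqref{eq:goodlambda} follows when $\Theta=\Theta(n,s)$ is large.
\end{proof}

\section{Transversal decoupling}\label{sec:transversal}

In this section $n\ge2$, $2<p<\frac{2n}{n-1}$, $s=p/2$, and $\rho$ is given by Proposition \ref{prop:LW}.

\begin{defn}\label{defn:normals}
Let $\tau\sub\Omega$ be finite. A function $\ell\in\A(\Omega)$ is \emph{active} on $\tau$ if $\max_\tau\ell\ge2\min_\tau\ell$. In this case $\nabla\ell/|\nabla\ell|$ is called a \emph{normal} of $\tau$.
\begin{itemize}
\item A unit vector $u$ \emph{crosses} $\tau$ if $\tau$ has normals $\nu,\nu'$, possibly equal, with $\nu\cdot u\le0\le\nu'\cdot u$.
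\item An $n$-tuple $(\tau_1,\dots,\tau_n)$ is \emph{transversal} if, after one linear change of coordinates, every normal $\nu$ of every $\tau_a$ satisfies $|\nu-\mathbf e_a|\le\rho/4$.
\end{itemize}
\end{defn}

A $10$-separated set with at least two points always has a normal.

\subsection{The multilinear estimate}

\begin{prop}\label{prop:multilinear}
Let $X$ and $f_\xi$ be as in \eqref{eq:dec}. Let $\tau_1,\dots,\tau_n\sub X$ have at least two points each and form a transversal tuple. Then for all $y_1,\dots,y_n\in\R^n$,
\[
\Big\|\prod_a|f_{\tau_a}(\cdot-y_a)|^{1/n}\Big\|_p\lesssim\Dec_n(N,p)^{1-\frac1{2n}}S(X).
\]
\end{prop}

\begin{proof}
The inequality is invariant under linear changes of coordinates, so we use the coordinates of Definition \ref{defn:normals}. Write $S=S(X)$, fix $a$, and put $\tau=\tau_a$ and $v=f_\tau$. We claim that
\begin{equation}\label{eq:split}
|v|^2=g+b,\qquad\supp\widehat g\sub\Gamma_a(\rho),\qquad\|b\|_s\lesssim S(S+\|v\|_p).
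\end{equation}
This property is preserved by translating $v$. Since $\|v\|_p\le\Dec_n(N,p)S$, the proposition then follows from Proposition \ref{prop:LW}.

\emph{Step 1: geometry of the Fourier supports.} For each pair of distinct points of $\tau$, choose $\ell\in\A(\Omega)$ with $|\nabla\ell|=1$ whose values at the two points have ratio at least $e^9$. These functions are active on $\tau$. Let $h$ be their pointwise minimum, and let $\delta_\xi=h(\xi)/3$. Suppose that $\xi\ne\xi'$ are in $\tau$, $\zeta\in B_\Omega(\xi,1)$, $\zeta'\in B_\Omega(\xi',1)$ and $\omega=\zeta'-\zeta$. Then
\begin{equation}\label{eq:pairs}
|\omega|\ge\max(\delta_\xi,\delta_{\xi'}),\qquad|\omega_a|\le\tfrac\rho4|\omega|+9\max(\delta_\xi,\delta_{\xi'}).
\end{equation}
Indeed, let $\ell$ be the function chosen for this pair, say with $\ell(\xi')\ge e^9\ell(\xi)$. Then $|\omega|\ge\ell(\zeta')-\ell(\zeta)\ge(e^{-1}-e^{-8})\ell(\xi')\ge\ell(\xi')/3$, which gives the first inequality. Next let $\ell$ be a function attaining the minimum $h(\zeta)$. Since $\ell(\zeta')>0$, we have $\nabla\ell\cdot\omega\ge-h(\zeta)\ge-9\delta_\xi$, and so $\omega_a\ge-\frac\rho4|\omega|-9\delta_\xi$. Exchanging the two points gives the second inequality.

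\emph{Step 2: the decomposition.} Let $T$ be a smooth multiplier, homogeneous of degree $0$, equal to $1$ on $\Gamma_a(\rho/2)$ and supported in $\Gamma_a(\rho)$. It is bounded on $L^s$. We take $g=T|v|^2$ and $b=(1-T)|v|^2$. For $k\in\Z$ put
\[
v_k=\sum_{2^k\le\delta_\xi<2^{k+1}}f_\xi,\qquad q_k=\sum_{2^k\le\delta_\xi<2^{k+1}}|f_\xi|^2,\qquad q=\sum_kq_k,
\]
where $\xi$ ranges over $\tau$, and let $v_{<k}=\sum_{j<k}v_j$ and $v_{\ge k}=v-v_{<k}$. Then
\[
|v|^2=q+\sum_kF_k,\qquad F_k=2\operatorname{Re}(v_k\overline{v_{<k}})+|v_k|^2-q_k,
\]
and $\|q\|_s\le S^2$. Let $\Delta_k$ be the dilates by $2^k$ of a fixed smooth multiplier which is supported in an annulus and equals $1$ near $\{1\le|\omega|\le100/\rho\}$. By \eqref{eq:pairs}, every frequency $\omega$ of $F_k$ has $|\omega|\ge2^k$, and lies in the interior of $\Gamma_a(\rho/2)$ if $|\omega|\ge100\cdot2^k/\rho$. Hence $(1-T)F_k=(1-T)\Delta_kF_k$. Theorem \ref{thm:LP} (2) now gives
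\begin{equation}\label{eq:b}
\|b\|_s\lesssim S^2+\Big\|\Big(\sum_k|\Delta_kF_k|^2\Big)^{1/2}\Big\|_s.
\end{equation}

\emph{Step 3: local orthogonality.} Take a function $w$ comparable to $(1+|x|)^{-n-1}$ with $\widehat w$ supported in $\{|\omega|\le1/2\}$, and let $w_k=2^{kn}w(2^k\cdot)$. By the first inequality in \eqref{eq:pairs},
\[
|v_k|^2*w_k=q_k*w_k,\qquad|v_{\ge k}|^2*w_k\le q*w_k\lesssim Mq.
\]
In particular $|v_{<k}|^2*w_k\lesssim M(|v|^2)+Mq$. By Cauchy--Schwarz,
\[
|\Delta_kF_k|\lesssim|F_k|*w_k\lesssim(q_k*w_k)^{1/2}\big(M(|v|^2)+Mq\big)^{1/2}.
\]
The triangle inequality gives $\|\sum_kq_k*w_k\|_s\lesssim S^2$. Inserting these bounds in \eqref{eq:b} and using H\"older's inequality proves \eqref{eq:split}.
\end{proof}

\subsection{Existence of transversal tuples}
The change of coordinates in the next proof is Forster's \cite{Fo}.

\begin{lem}\label{lem:Forster}
There is $\theta=\theta(n,p)>0$ with the following property. Consider finitely many finite sets $\tau\sub\Omega$, each having a normal, with positive weights $w_\tau$ of sum $1$. Suppose that for every unit vector $u$, the sets crossed by $u$ have total weight at most $\theta$. Then some $n$ of the sets form a transversal tuple.
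\end{lem}

\begin{proof}
We may assume $\theta<1/n$. Choose a normal $\nu_\tau$ of each $\tau$. Any hyperplane through the origin contains vectors $\nu_\tau$ of total weight at most $\theta$. By compactness there is $c>0$ such that, for every unit vector $u$, those with $|\nu_\tau\cdot u|<c$ have weight at most $\theta$. If $E\in SL_n(\R)$ has norm $t$, then its least singular value is at least $t^{-(n-1)}$, and hence
\[
\sum_\tau w_\tau\log|E\nu_\tau|\ge(1-n\theta)\log t+\log c.
\]
The left side therefore attains its minimum over $SL_n(\R)$. The hypothesis and the conclusion are invariant under linear changes of coordinates, so we may assume that the minimum is attained at the identity. Differentiating in $E$ gives $\sum_\tau w_\tau\nu_\tau\otimes\nu_\tau=I/n$.

Let $\rho'>0$ be small. If $\tau$ has a normal at angle at least $\rho'$ from $\nu_\tau$, then a random unit vector crosses $\tau$ with probability at least $\rho'/\pi$. Such sets have total weight at most $\pi\theta/\rho'$, which is at most $\frac1{2n}$ if $\theta$ is small. The sum of $w_\tau\nu_\tau\otimes\nu_\tau$ over the other sets is then at least $I/(2n)$. By the Cauchy--Binet formula, some $n$ of them satisfy $|\det(\nu_{\tau_1},\dots,\nu_{\tau_n})|\ge(2n)^{-n/2}$. The linear map sending each $\nu_{\tau_a}$ to $\mathbf e_a$ has norm $O(1)$. In the corresponding coordinates the normals of $\tau_a$ are within $O(\rho')$ of $\mathbf e_a$, and it remains to take $\rho'$ small compared with $\rho$.
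\end{proof}

\section{A broad--narrow inequality without a common scale}\label{sec:narrow}

The boxes $P_j$ in the next proposition are unrelated to each other. It is essential that the constant in front of the first term does not depend on $J$.

\begin{prop}\label{prop:narrow}
Let $2\le p<\infty$. For $1\le j\le J$, let $P_j\sub\R^n$ be a parallelepiped centred at the origin, and let $v_j\in L^p(\R^n)$ be Fourier supported in a translate of $RP_j$. Let $\mathcal T$ be a set of $n$-tuples of indices, and call $H\sub\{1,\dots,J\}$ \emph{narrow} if it contains no tuple from $\mathcal T$. Suppose that there are constants $c_j\ge0$ such that
\begin{equation}\label{eq:narrow}
\Big\|\sum_{j\in H}g_j\Big\|_p\le\Big(\sum_{j\in H}c_j^2\|g_j\|_p^2\Big)^{1/2}
\end{equation}
whenever $H$ is narrow and $\supp\widehat g_j\sub\supp\widehat v_j+P_j$. Then
\[
\Big\|\sum_jv_j\Big\|_p\le C\Big(\sum_jc_j^2\|v_j\|_p^2\Big)^{1/2}+\frac14\max_j\|v_j\|_p+C_{J,R}\,\mathcal M,
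\]
where $C=C(n,p)$ and
\[
\mathcal M:=\sup_{(j_1,\dots,j_n)\in\mathcal T}\ \sup_{y_1,\dots,y_n\in\R^n}\Big\|\prod_a|v_{j_a}(\cdot-y_a)|^{1/n}\Big\|_p .
\]
\end{prop}

We prove this in the rest of the section. Put $v=\sum_jv_j$ and assume that $\max_j\|v_j\|_p=1$. We use a large parameter $\Lambda$ and a small parameter $\delta$.

\subsection{Tilings}
Fix a Schwartz function $\varphi$ of integral $1$ with $\widehat\varphi$ supported in $[-1,1]^n$. Let $\varphi_j$ be its linear image with integral $1$ and Fourier support in $P_j$. Let $T_j$ be the parallelepiped dual to $P_j$, dilated by $\Lambda$. Tile $\R^n$ by translates of $T_j$, write $T_j(x)$ for the tile containing $x$, and put
\[
\eps_j(x):=\int|\varphi_j(y)|\,1_{\{x-y\notin T_j(x)\}}\,dy\lesssim1 .
\]
The mean of $\eps_j(x)$ over all translations of the tiling is $O(1/\Lambda)$. We may thus fix the tiling so that
\begin{equation}\label{eq:boundary}
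\|v_j\eps_j\|_p^p\lesssim1/\Lambda.
\end{equation}
For a tile $T$ of the $j$-th tiling let $v_j^*(T)=\sup_T|v_j|$. The Fourier support of $v_j$ gives the usual locally constant estimate
\begin{equation}\label{eq:locconst}
\sum_T|T|\,v_j^*(T)^p\lesssim_{\Lambda,R}1.
\end{equation}

\subsection{Enlarging the set of significant indices}
Let
\[
H_0(x):=\{j:|v_j(x)|\ge|v(x)|/(2J)\}.
\]
If $H\supseteq H_0(x)$, then $|v(x)|\le2|\sum_{j\in H}v_j(x)|$.

We define increasing set-valued functions $H_0\sub H_1\sub\cdots$. Suppose that $H_i$ has been defined. Call a set $H$ \emph{dense} in a tile $T$ of the $j$-th tiling if
\begin{equation}\label{eq:dense}
\int_{\{x\in T\,:\,j\in H_0(x),\ H_i(x)=H\}}|v|^p>\delta|T|\,v_j^*(T)^p.
\end{equation}
Let $H_{i,j}(T)$ be the union of the sets that are dense in $T$, and put
\[
H_{i+1}(x):=H_i(x)\cup\bigcup_{j\in H_0(x)}H_{i,j}(T_j(x)).
\]

We claim that there are positive measures $\mu_i$ of mass $O_{i,J,\delta}(1)$ such that
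\begin{equation}\label{eq:translate}
|v(x)|^{p/n}\le(|v_k|^{p/n}*\mu_i)(x)\qquad\text{whenever }k\in H_i(x).
\end{equation}
For $i=0$ take a multiple of the Dirac mass. Assume \eqref{eq:translate} for $i$, and let $k\in H_{i+1}(x)\setminus H_i(x)$. Then $k$ belongs to a set $H$ that is dense in $T=T_j(x)$ for some $j\in H_0(x)$. Let $E$ be the domain of integration in \eqref{eq:dense}. We have $|v|\le2Jv_j^*(T)$ both on $E$ and at $x$. Hence \eqref{eq:dense} gives
\[
|v(x)|^{p/n}\lesssim_Jv_j^*(T)^{p/n}\lesssim_{J,\delta}\frac1{|T|}\int_E|v|^{p/n}\le\frac1{|T|}\int_{x+(T_j-T_j)}|v_k|^{p/n}*\mu_i.
\]
So we may take $\mu_{i+1}=\mu_i+C_{J,\delta}\sum_j|T_j|^{-1}1_{T_j-T_j}*\mu_i$.

\subsection{Stabilisation}
For each $x$ there are at most $J$ values of $i$ with $H_{i+1}(x)\ne H_i(x)$. We can therefore fix $i<2J$ such that the set $G=\{H_{i+1}=H_i\}$ satisfies
\begin{equation}\label{eq:stable}
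\|v\|_p^p\le2\int_G|v|^p.
\end{equation}
We divide $G$ into three parts.

Let $G_1$ consist of the $x\in G$ for which $H_i(x)$ is not narrow. Multiply the inequalities \eqref{eq:translate} over a tuple of $\mathcal T$ contained in $H_i(x)$, sum over the tuples and use Fubini's theorem. This gives $\int_{G_1}|v|^p\lesssim_{J,\delta}\mathcal M^p$.

Let $G_2$ consist of the $x\in G$ such that, for some $j\in H_0(x)$, the set $H_i(x)$ is not dense in $T_j(x)$. Summing the negation of \eqref{eq:dense} over $j$, $T$ and $H$, and using \eqref{eq:locconst}, we get $\int_{G_2}|v|^p\lesssim_{J,\Lambda,R}\delta$.

Let $G_3=G\setminus(G_1\cup G_2)$. If $x\in G_3$ and $j\in H_0(x)$, then
\[
H_i(x)\sub H_{i,j}(T_j(x))\sub H_{i+1}(x)=H_i(x),
\]
so these sets coincide. Let $\chi_{j,H}$ be the indicator of the union of the tiles $T$ of the $j$-th tiling with $H_{i,j}(T)=H$, and let $\tilde\chi_{j,H}=\chi_{j,H}*\varphi_j$. Then
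\[
|\chi_{j,H}-\tilde\chi_{j,H}|\le\eps_j,\qquad\sum_H|\tilde\chi_{j,H}|\le\|\varphi\|_1 .
\]
For $x\in G_3$ and $H=H_i(x)$ we have just seen that $\chi_{j,H}(x)=1$ for all $j\in H_0(x)$. Consequently
\[
|v(x)|\le2\Big|\sum_{j\in H}v_j\chi_{j,H}(x)\Big|\le2\Big|\sum_{j\in H}v_j\tilde\chi_{j,H}(x)\Big|+2\sum_j|v_j\eps_j(x)|.
\]
The function $v_j\tilde\chi_{j,H}$ is Fourier supported in $\supp\widehat v_j+P_j$. By \eqref{eq:narrow} and Minkowski's inequality in $\ell^{p/2}$,
\[
\sum_{H\text{ narrow}}\Big\|\sum_{j\in H}v_j\tilde\chi_{j,H}\Big\|_p^p\le\Big(\sum_jc_j^2\Big(\sum_H\|v_j\tilde\chi_{j,H}\|_p^p\Big)^{\frac2p}\Big)^{\frac p2}\lesssim\Big(\sum_jc_j^2\|v_j\|_p^2\Big)^{\frac p2}.
\]
Together with \eqref{eq:boundary}, this yields $\int_{G_3}|v|^p\lesssim(\sum_jc_j^2\|v_j\|_p^2)^{p/2}+J^p/\Lambda$.

We insert the three bounds in \eqref{eq:stable}, and choose first $\Lambda$ large and then $\delta$ small. This proves Proposition \ref{prop:narrow}. \qed

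\section{Locating the degenerate part}\label{sec:partition}

Let $n\ge2$. For a unit vector $u$, let $\pi_u$ be the orthogonal projection onto $u^\perp$, and put
\[
d_u(\xi,\xi'):=d_{\pi_u\Omega}(\pi_u\xi,\pi_u\xi').
\]
This is the supremum of $|\log(\ell(\xi)/\ell(\xi'))|$ over the $\ell\in\A(\Omega)$ with $\nabla\ell\cdot u=0$. In particular $d_u\le d_\Omega$, and the balls of $d_u$ are convex.

Fix $X\sub\Omega$ with $\#X\le N$, and parameters $K,L\ge2$. We call $\xi\in X$ \emph{$u$-light} if
\[
\#\{\xi'\in X:d_u(\xi,\xi')\le1\}\le N/K.
\]

\begin{prop}\label{prop:partition}
There is $r_0=r_0(n)\in(0,1)$ such that $X$ can be partitioned into at most $L$ \emph{degenerate sets} $Z$ and a family of \emph{cells} $\tau$ with the following properties.
\begin{enumerate}
\item For each $Z$ there is a unit vector $u$ such that all points of $Z$ are $u$-light.
\item There is a bounded open polytope $\Omega_0\supseteq\Omega$, defined by $m\lesssim(KL)^{(n+1)^2}$ inequalities, such that $\tau\sub B_{\Omega_0}(\zeta_\tau,r_0)$ for some points $\zeta_\tau$ that are $r_0$-separated in $\Omega_0$.
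\item For every unit vector $u$, the cells crossed by $u$ contain at most $2N/L$ points in total.
\end{enumerate}
\end{prop}

Crossing is always understood with respect to the original set $\Omega$.

\begin{proof}
\emph{Step 1: construction.} As long as there is a $u$ for which at least $N/L$ of the remaining points are $u$-light, remove these points and declare them a degenerate set. Lightness is always measured in the original set $X$. After at most $L$ steps we are left with a set $X'$ that contains fewer than $N/L$ $u$-light points for every $u$.

Let $W$ be given by Theorem \ref{thm:net} for $X$, with $\eps_1=((2n+2)KL)^{-1}$. For each nonempty subset of $W\cap\Omega$ with at most $n+1$ elements, take the $n$ functions of Lemma \ref{lem:geometry} (4) at its centroid. Add $n+1$ functions defining a simplex that contains $\Omega$, and let $\Omega_0$ be the set where all these functions are positive. Let the $\zeta_\tau$ form a maximal subset of $X'$ that is $r_0$-separated in $\Omega_0$, and form the cells by assigning each point of $X'$ to a nearest $\zeta_\tau$ for $d_{\Omega_0}$. Properties (1) and (2) hold.

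\emph{Step 2: a single ball of $d_u$.} Fix $u$, and let $Y$ be the intersection of $X'$ with a ball of radius $2$ for $d_u$. We claim that at most $(2n+2)\eps_1N$ points of $Y$ lie in cells crossed by $u$.

If $W\cap\conv Y$ is empty, then $\#Y\le\eps_1N$. Otherwise let $k$ be the dimension of its affine span. Choose $w_0,\dots,w_k\in W\cap\conv Y$ spanning a simplex of maximal $k$-volume, and let $c$ be their centroid. By maximality, $W\cap\conv Y$ is contained in
\[
\Sigma:=\Big\{\sum_i\lambda_iw_i:\sum_i\lambda_i=1,\ |\lambda_i|\le1\Big\}.
\]
The complement of $\Sigma$ is a union of at most $2(k+1)+2(n-k)=2n+2$ open half-spaces. The intersection of each of them with $\conv Y$ is a convex set that misses $W$. Hence $\#(Y\setminus\Sigma)\le(2n+2)\eps_1N$, and it suffices to show that the cell $\tau$ of a point $\xi\in Y\cap\Sigma$ is not crossed by $u$.

Every $\ell\in\A(\Omega)$ satisfies $\ell(\xi)\le\sum_i\ell(w_i)\le(n+1)\ell(c)$. The $n$ functions $\ell_j$ chosen at $c$ belong to $\A(\Omega_0)$, so for $\xi'\in\tau$,
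\[
|\ell_j(\xi')-\ell_j(\xi)|\le(e^{2r_0}-1)\ell_j(\xi)\le(n+1)(e^{2r_0}-1)\ell_j(c).
\]
Thus $|\xi'-\xi|_c\le t:=2n(n+1)(e^{2r_0}-1)$, where the norm is that of $\Omega$. If $\ell$ is active on $\tau$, it follows that
\begin{equation}\label{eq:active}
\ell(\xi)\le\max_\tau\ell\le2\big(\max_\tau\ell-\min_\tau\ell\big)\le4t\,\ell(c).
\end{equation}
If $u$ crossed $\tau$, some convex combination $\ell$ of two active functions would have $\nabla\ell\cdot u=0$. By \eqref{eq:active} it would satisfy $\ell(\xi)\le4t\ell(c)$. But $c\in\conv Y$, so $d_u(\xi,c)\le4$ and $\ell(c)\le e^4\ell(\xi)$. This is impossible once $r_0$ is so small that $4te^4<1$. The claim follows.

\emph{Step 3: summation.} Among the points of $X$ that are not $u$-light, choose a maximal subset with mutual $d_u$-distances greater than $2$. The balls of radius $1$ about the chosen points are disjoint, and each contains more than $N/K$ points of $X$. So there are at most $K$ of them, and the concentric balls of radius $2$ cover all points that are not $u$-light. By Step 2, the cells crossed by $u$ contain at most $K(2n+2)\eps_1N=N/L$ such points. They also contain fewer than $N/L$ $u$-light points. This proves (3).
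\end{proof}

\section{Decoupling for arbitrary convex sets}\label{sec:induction}

In this section we prove Theorem \ref{thm:main}. The case $p=2$ follows from Plancherel's theorem. We treat $2<p<\frac{2n}{n-1}$ first and the endpoint last.

\subsection{Choice of parameters}
We use induction on $n$. By the induction hypothesis, or by Lemma \ref{lem:polytope} if $n=2$,
\begin{equation}\label{eq:lower}
\Dec_{n-1}(N,p)\lesssim_\eps N^\eps\qquad\text{for every }\eps>0.
\end{equation}
Write $D(N)=\Dec_n(N,p)$, and let $\eta\in[0,\frac12]$ be the infimum of the $\alpha$ for which $D(N)\lesssim_\alpha N^\alpha$. Suppose for contradiction that $\eta>0$. Since $\eta$ is determined by $n$ and $p$, implicit constants may depend on it.

Let $L$ be a large integer and $K=L^{4/\eta}$. Fix an integer $C_0=C_0(n,p)\ge1$ so large that $J:=L^{C_0}$ satisfies
\begin{equation}\label{eq:J}
m^{n/2}J^{-\eta/2}\lesssim L^{-1},
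\end{equation}
where $m$ is as in Proposition \ref{prop:partition}. Put
\[
\eps_0=\frac\eta{8C_0},\qquad\beta=\eta-\eps_0\in[\eta/2,\eta).
\]
We shall choose $L$, and then $A$, so that
\begin{equation}\label{eq:goal}
D(N)\le AN^\beta\qquad\text{for all }N.
\end{equation}
This contradicts the definition of $\eta$. Below, implicit constants do not depend on $L$, $A$ or $N$.

If $A\ge(2J)^{1/2}$, then \eqref{eq:goal} is trivial for $N\le2J$. Let $N>2J$ and assume \eqref{eq:goal} for all smaller values. Take $\Omega$, $X$ and $f_\xi$ as in \eqref{eq:dec} with $S(X)=1$, and apply Proposition \ref{prop:partition}. Each $f_\tau$ is Fourier supported in $B_{\Omega_0}(\zeta_\tau,2)$.

\subsection{Degenerate sets}
Let $Z$ be a degenerate set, consisting of $u$-light points. Take a maximal subset of $Z$ that is $1$-separated for $d_u$, and assign each point of $Z$ to a nearest point of this subset. This divides $Z$ into groups $Y$ with $\#Y\le N/K$. The Fourier supports of the $f_Y$ project into balls of radius $2$ in $\pi_u\Omega$ whose centres are $1$-separated. By \eqref{eq:lower} and Lemma \ref{lem:weights} in dimension $n-1$, with weights $\#Y/N$, followed by the induction hypothesis,
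\[
\|f_Z\|_p\lesssim\Big(\sum_Y\Big(\frac N{\#Y}\Big)^{\eta/2}A^2(\#Y)^{2\beta}S(Y)^2\Big)^{1/2}\le AN^\beta K^{-\eta/4}S(Z).
\]
Here $K^{-\eta/4}=L^{-1}$, and there are at most $L$ degenerate sets. By Cauchy--Schwarz,
\begin{equation}\label{eq:part1}
\Big\|\sum_Zf_Z\Big\|_p\lesssim L^{-1/2}AN^\beta.
\end{equation}

\subsection{Small cells}
Call a cell \emph{small} if $\#\tau\le N/J$, and \emph{large} otherwise. By Lemma \ref{lem:polytope} for $\Omega_0$, the induction hypothesis and \eqref{eq:J},
\begin{equation}\label{eq:part2}
\Big\|\sum_{\tau\text{ small}}f_\tau\Big\|_p\lesssim m^{n/2}A(N/J)^\beta\lesssim L^{-1}AN^\beta.
\end{equation}

\subsection{Large cells}
There are at most $J$ large cells. Each has at least two points, so it has a normal and is crossed by some unit vector. Hence $\#\tau\le2N/L<N$, and
\begin{equation}\label{eq:cell}
\|f_\tau\|_p\le A(\#\tau)^\beta S(\tau).
\end{equation}

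We apply Proposition \ref{prop:narrow} to the functions $f_\tau$, $\tau$ large, with $\mathcal T$ the set of transversal tuples. Let $P_\tau$ be a centred parallelepiped that is contained in, and comparable to, the set $\{|v|_{\zeta_\tau}\le e^{-2}/2\}$, where the norm is that of $\Omega_0$. By Lemma \ref{lem:geometry} we may take $R\lesssim1$, and
\[
\supp\widehat{f_\tau}+P_\tau\sub B_{\Omega_0}(\zeta_\tau,3).
\]

Let $H$ be a family of large cells containing more than $L^{-1/2}N$ points in total. Give its cells weights proportional to $\#\tau$. By Proposition \ref{prop:partition} (3), the cells crossed by any unit vector have weight at most $2L^{-1/2}$. For large $L$, Lemma \ref{lem:Forster} shows that $H$ is not narrow. Thus every narrow $H$ satisfies
\[
\sum_{\tau\in H}\frac{L^{1/2}\#\tau}{N}\le1 .
\]
Now apply Lemma \ref{lem:weights} to $\Omega_0$, in the same dimension $n$, with these weights and with $\alpha=\eta+\eps_0/2$. It shows that \eqref{eq:narrow} holds with
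\[
c_\tau\lesssim\Big(\frac N{L^{1/2}\#\tau}\Big)^{\eta+\eps_0}.
\]
Since $N/\#\tau\le J$ and $J^{2\eps_0}=L^{\eta/4}$, we have
\[
c_\tau(\#\tau)^\beta\lesssim L^{-\eta/2}\Big(\frac N{\#\tau}\Big)^{2\eps_0}N^\beta\le L^{-\eta/4}N^\beta.
\]
We bound the first term in Proposition \ref{prop:narrow} using \eqref{eq:cell}, the second using $\|f_\tau\|_p\le D(N)$, and the third using Proposition \ref{prop:multilinear}. The result is
\begin{equation}\label{eq:part3}
\Big\|\sum_{\tau\text{ large}}f_\tau\Big\|_p\le CL^{-\eta/4}AN^\beta+\frac14D(N)+C_LD(N)^{1-\frac1{2n}}.
\end{equation}

\subsection{Closing the induction}
By Young's inequality, the last term in \eqref{eq:part3} is at most $\frac14D(N)+C_L'$. Add \eqref{eq:part1}, \eqref{eq:part2} and \eqref{eq:part3}, and take the supremum over $\Omega$, $X$ and the $f_\xi$. We obtain
\[
D(N)\le CL^{-\eta/4}AN^\beta+\tfrac12D(N)+C_L'.
\]
Choose $L$ with $CL^{-\eta/4}\le1/4$, and then $A\ge\max(4C_L',(2J)^{1/2})$. Since $D(N)$ is finite, \eqref{eq:goal} follows. Hence $\eta=0$, which proves Theorem \ref{thm:main} for $p<\frac{2n}{n-1}$.

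\subsection{The endpoint}
Let $p=\frac{2n}{n-1}$ and $2<p_0<p$. By Lemma \ref{lem:geometry}, there are smooth multipliers $\Pi_\xi$, equal to $1$ near $B_\Omega(\xi,1)$ and supported in $B_\Omega(\xi,2)$, whose kernels have $L^1$ norm $O(1)$. Consider the map $(g_\xi)\mapsto\sum_\xi\Pi_\xi g_\xi$. Its norm from $\ell^2(L^{p_0})$ to $L^{p_0}$ is $O_{p_0,\eps}(N^\eps)$ by Lemma \ref{lem:parameters}, and its norm from $\ell^2(L^\infty)$ to $L^\infty$ is $O(N^{1/2})$. Interpolation gives
\[
\Dec_n(N,p)\lesssim_{p_0,\eps}N^{\eps+\frac12(1-\frac{p_0}p)}.
\]
Taking $p_0$ close to $p$ completes the proof of Theorem \ref{thm:main}. \qed

\section{Exponential sums over sets in convex position}\label{sec:sums}

\begin{proof}[Proof of Theorem \ref{thm:points}]
By H\"older's inequality we may take $p=\frac{2n}{n-1}$. For each $\xi\in X$ there is an affine function $\ell_\xi$ with $|\nabla\ell_\xi|=1$ that vanishes at $\xi$ and is positive on $X\setminus\{\xi\}$. Let $\Omega$ be the open $\delta$-neighbourhood of $\conv X$. Then $\ell_\xi+\delta\in\A(\Omega)$, so $X$ is $10$-separated in $\Omega$ when $\delta$ is small enough.

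Let $\psi\ne0$ be a Schwartz function with compact Fourier support. For large $R$, the function $f_\xi(x)=a_\xi e^{2\pi i\xi\cdot x}\psi(x/R)$ is Fourier supported in $B_\Omega(\xi,1)$. Apply Theorem \ref{thm:main}, divide by $R^{n/p}\|\psi\|_p$, and let $R\to\infty$. By almost periodicity, the left side tends to the $L^p_\#$ norm of the exponential sum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:applications}]
Write $F_Y(x)=\sum_{\xi\in Y}e^{2\pi i\xi\cdot x}$ and $p=\frac{2n}{n-1}$. Then $\|F_X\|_{L^2_\#}=N^{1/2}$ and $\|F_X\|_{L^p_\#}\lesssim_\eps N^{1/2+\eps}$. Part (1) follows from H\"older's inequality between the exponents $1$, $2$ and $p$. The number of solutions in (2) is
\[
\|F_X\|_{L^{2k}_\#}^{2k}\le N^{2k-p}\|F_X\|_{L^p_\#}^p\lesssim_\eps N^{2k-\frac p2+p\eps}.
\]
For (3), the mean value of $F_XF_Y\overline{F_{X+Y}}$ equals $N\#Y$. Since $\frac1p+\frac1{2n}+\frac12=1$,
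\[
N\#Y\le\|F_X\|_{L^p_\#}\|F_Y\|_{L^{2n}_\#}\|F_{X+Y}\|_{L^2_\#}\lesssim_\eps N^{\frac12+\eps}(\#Y)^{1-\frac1{2n}}\big(\#(X+Y)\big)^{\frac12}.
\]
Rearranging and renaming $\eps$ gives the result.
\end{proof}

\end{document}
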